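\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage{enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\dist}{dist}

\subjclass[2020]{Primary: 53E10; Secondary: 53C42, 35J93.}
\keywords{Mean curvature flow, translating soliton, convexity, $k$-convexity, entire graph, catenoid.}

\begin{document}

\title[Convexity of translating solitons]
{Sharp convexity theorems for translating solitons to the mean curvature flow in $\R^{n+1}$}
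\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every entire graphical translating soliton in $\R^{n+1}$ is convex if $n\le 7$, and that every complete immersed two-sided $(n-1)$-convex translating soliton is convex in all dimensions. The first statement is sharp by examples of D\'avila, del Pino and Wei. We show that the second is sharp by constructing, for every $n\ge3$, a complete mean convex translating soliton which is not convex.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Sigma^n\subset\R^{n+1}$, $n\geq2$, be a connected two-sided hypersurface with unit normal $\nu$, second fundamental form $A$ and mean curvature vector $H\nu$. Put $e=e_{n+1}$. The translates $\Sigma_t=\Sigma+te$ move by mean curvature exactly when
\begin{equation}\label{eq:tr}
H=\langle\nu,e\rangle ,
\end{equation}
and $\Sigma$ is then called a translating soliton, or \emph{translator}. It is \emph{mean convex} if $H>0$, which holds for instance for every translating graph over a domain in $\R^n$. Let $\kappa_1\le\dots\le\kappa_n$ be the principal curvatures. A mean convex translator is \emph{$k$-convex} if $\kappa_1+\dots+\kappa_k\ge0$, and \emph{convex} if $\kappa_1\geq0$.

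Spruck and Xiao \cite{SX} proved that complete mean convex translators in $\R^3$ are convex. Together with the work of Wang \cite{Wang}, this led to the classification of complete translating graphs in $\R^3$ by Hoffman, Ilmanen, Mart\'in and White \cite{HIMW}.

For $n\ge3$, convexity has been obtained under additional hypotheses. It holds for noncollapsed translators \cite{W03,HK}, and for translators with bounded curvature and at most two distinct principal curvatures \cite{BLT}. Spruck and Sun \cite{SS} proved it for uniformly 2-convex translators, and Xie and Yu \cite{XY} removed the uniformity. Lee, Naff and Zhu \cite{LNZ} proved it for ancient flows with $|A|\le CH$, finite entropy and polynomial curvature growth. Bamler and Lai \cite{BL} classified the ancient flows whose blow-down is a multiplicity one cylinder, and these are all convex. In the opposite direction, D\'avila, del Pino and Wei \cite{DPW} recently constructed nonconvex entire translating graphs for every $n\ge8$.

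In this paper we determine the values of $k$ for which $k$-convexity implies convexity, and the dimensions in which entire translators are convex. We shall use the condition
\begin{equation}\label{eq:F}
|A|(p_j)\to0\quad\text{for every sequence $p_j\in\Sigma$ with $H(p_j)\to0$.}
\end{equation}
It holds on a convex translator, where $|A|\le H$.

\begin{theorem}\label{thm:imm}
Let $\Sigma^n\subset\R^{n+1}$ be a complete immersed two-sided mean convex translator.
\begin{enumerate}[i.]
\item If $\Sigma$ is $(n-1)$-convex, or more generally if $|A|\le CH$ for some constant $C$, then $\Sigma$ is convex.
\item If $n\le7$, then $\Sigma$ is convex if and only if it satisfies \eqref{eq:F}.
\end{enumerate}
\end{theorem}

For graphs no curvature hypothesis is needed. We call the graph of $u:\Omega\to\R$ \emph{proper} if $|u|\to\infty$ at every point of $\partial\Omega$. In particular entire graphs are proper.

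\begin{theorem}\label{thm:graph}
Let $\Sigma$ be a translator which is a proper graph over a convex domain $\Omega\subset\R^n$. If $n\le7$, or if $\Omega\neq\R^n$, then $\Sigma$ is convex. If $n\ge 8$ and $\Sigma$ is not convex, then every blow-down of the flow $\Sigma_t$ is a nonflat minimal cone.
\end{theorem}

In view of \cite{DPW}, all entire translators in $\R^{n+1}$ are convex precisely when $n\le7$, as in the Bernstein problem. The convexity of $\Omega$ cannot be dropped, and the theorem of Spruck and Xiao fails in every higher dimension.

\begin{theorem}\label{thm:ex}
For every $\lambda\ge5$ there is a complete nonconvex translator in $\R^4$ which is a graph over the outside of a catenoid,
\[
\Big\{x\in\R^3:\ \sqrt{x_1^2+x_2^2}>\lambda\cosh(x_3/\lambda)\Big\}.
\]
Its product with $\R^{n-3}$ is a complete mean convex, nonconvex translator in $\R^{n+1}$.
\end{theorem}

Thus for $n\geq3$, $k$-convexity implies convexity of complete translators if and only if $k\le n-1$. The example is a translating counterpart of the eternal flow out of the catenoid found by Mramor and Payne \cite{MP}. Combining our analysis with \cite[Theorem 1.2]{BL}, we also obtain the following classification. This is the only place where \cite{BL} is used.

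\begin{corollary}\label{cor:class}
If $n\le7$, every entire translating graph in $\R^{n+1}$ is, up to a rigid motion and a dilation, a bowl soliton or one of the entire translators of \cite{HIMW}, possibly times a Euclidean factor.
\end{corollary}

The proofs in \cite{SX,SS} apply the Omori--Yau principle to a quotient of curvatures which is bounded by hypothesis. Here no such bound is available at the outset, and we argue through the blow-down. Under \eqref{eq:F} the translator is a proper graph over a convex domain, and such a graph is outward minimizing. We show that its blow-down is a cylinder, a hyperplane of multiplicity two, or a nonflat minimal cone. This step adapts White's theory of one-sided minimization, expanding holes and sheeting \cite{W00,W03}. White's theorems concern blow-ups of a compact flow, so we prove the versions we need. In the cylindrical case we localize a pinching estimate of the kind introduced by Huisken \cite{H84}; see \cite{Lang,LNZ,BN} for related estimates. In the multiplicity two case we prove that $\Sigma$ lies in a slab, which Wang \cite{Wang} did for convex solutions. We then prove that translators of our class in a slab are convex.

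Section \ref{sec:graphs} reduces the immersed case to graphs and records two barrier arguments. Section \ref{sec:limits} describes the blow-downs. Theorems \ref{thm:imm} and \ref{thm:graph} are proved in section \ref{sec:convex}. Section \ref{sec:example} contains the example and depends only on section \ref{sec:graphs}.

\section{Translators as graphs}\label{sec:graphs}

Let $L=\Delta+\nabla_{e^T}$ be the drift Laplacian. On a translator
\begin{equation}\label{eq:L}
L\nu=-|A|^2\nu,\qquad LH=-|A|^2H,\qquad LA=-|A|^2A,\qquad Lx_i=0\quad(i\le n).
\end{equation}
We transfer functions from $\Sigma$ to $\Sigma_t$ by translation. The heat operator $\partial_t-\Delta$ along the normal flow then acts as $-L$. We write $\pi:\Sigma\to\R^n$ for the vertical projection, which is a local diffeomorphism when $H>0$.

\begin{lemma}\label{lem:F}
Let $\Sigma$ be a complete mean convex translator satisfying \eqref{eq:F}. Then
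\begin{enumerate}[i.]
\item for each $\delta>0$ there is $c>0$ such that, if $H(p)\ge\delta$, then $\pi$ has a local inverse through $p$ defined on the ball of radius $c$ about $\pi(p)$;
\item $|A|$ is bounded;
\item if $H(p_j)\to0$, then $H$ and $|A|$ tend to zero uniformly on the intrinsic balls of any fixed radius about $p_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\delta_0$ with $|A|\le1$ on $\{H\le\delta_0\}$, and let $H(p)\ge\delta$ with $\delta\le\delta_0$. Since $|\nabla H|\le|A|$, we have $H\ge\delta/2$ on the intrinsic ball of radius $\delta/2$ about $p$. By completeness, this ball contains a graph with gradient at most $2/\delta$ over the ball of radius $\delta^2/4$ about $\pi(p)$. This gives i. Interior estimates for this graph bound $|A|$ on $\{H\ge\delta_0\}$, which gives ii. Now iii.\ follows from the Harnack inequality for $H$ and \eqref{eq:F}.
\end{proof}

For $n=2$, arguments related to the next one appear in \cite{HRS,Sh}.

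\begin{proposition}\label{prop:graph}
A complete mean convex translator satisfying \eqref{eq:F} is a proper graph over $\R^n$, a half-space or a slab.
\end{proposition}

\begin{proof}
Suppose $H(p_j)\to0$ and $\pi(p_j)\to y$. Along a subsequence, $\nu(p_j)$ tends to the unit normal of a linear hyperplane $P\subset\R^n$. By Lemma \ref{lem:F} iii., for each $v\in P$ there are geodesics $\gamma_j$ with $\gamma_j(0)=p_j$ such that, on bounded intervals,
\begin{equation}\label{eq:geo}
\pi(\gamma_j(t))\to y+tv\ \text{ in }C^2,\qquad H(\gamma_j(t))\to0 .
\end{equation}

\begin{claim}\label{cl:tube}
Suppose that a segment in $\R^n$ has a lift to $\Sigma$, and that $\pi$ has local inverses through both endpoints of the lift on balls of radius $3\eps$. Then the lift extends to a continuous section of $\pi$ over the solid cylinder of radius $\eps$ around the segment.
\end{claim}

\begin{proof}
Use coordinates $(\tau,w)\in\R\times\R^{n-1}$ in which the segment is $\{|\tau|\le\ell,\ w=0\}$. Let $U$ be the set of $(\tau,w)$ with $|\tau|\le\ell$ for which the lift continues along the segment from $(\tau,0)$ to $(\tau,w)$, and let $s(\tau,w)\in\Sigma$ be the endpoint. Then $U$ is open in $\{|\tau|\le\ell\}$ and $s$ is continuous. Put
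\[
\varphi=|w|-a(1+\tau^2/\ell^2),\qquad D_a=\{|\tau|<\ell,\ \varphi<0\}.
\]
For small $a>0$ we have $\ol{D_a}\subset U$. If the claim fails, there is a smallest $a\le\eps$ for which some $y\in\ol{D_a}$ is not in $U$. Then $D_a\subset U$ and $\varphi(y)=0$. Moreover $|\tau|<\ell$ at $y$, by the hypothesis on the endpoints.

Let $y_j\to y$ along the normal segment ending at $y$, and put $p_j=s(y_j)$. By Lemma \ref{lem:F} i., $H(p_j)\to0$. Take $P$ as above. If $P$ is not tangent to $\partial D_a$ at $y$, it contains $v$ with $D\varphi(y)v<0$. If it is tangent, it contains $v$ with $D\varphi(y)v=0$ and $D^2\varphi(y)(v,v)<0$. By \eqref{eq:geo}, for small $\delta$ and large $j$ the function $\varphi\circ\pi\circ\gamma_j$ is decreasing on $[-\delta,\delta]$ in the first case and concave in the second. Passing to a subsequence, and possibly replacing $v$ by $-v$ in the second case, we find that it is nonincreasing on $[0,\delta]$ and that $y+\delta v\in D_a$. So $\pi\circ\gamma_j$ stays in $D_a$ on $[0,\delta]$, and $\gamma_j=s\circ\pi\circ\gamma_j$ there by uniqueness of lifts. Now \eqref{eq:geo} gives $H(s(y+\delta v))=0$, a contradiction.
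\end{proof}

Fix $p\in\Sigma$ and let $E$ be the set of endpoints of lifted segments starting at $p$. This set is open. To see that it is closed, let $q_j\in E$ converge to $q$. Prolong the corresponding segments by a fixed small length at both ends, and apply Claim \ref{cl:tube} with $\eps$ independent of $j$. For large $j$ the resulting section is defined on a convex set and has both $p$ and $q$ in its image, so $q\in E$. Hence $E=\Sigma$. It follows that $\pi$ is injective and that $\Sigma$ is the graph of a function $u$ over a convex domain $\Omega$.

Let $y\in\partial\Omega$ and $\pi(p_j)\to y$. Then $H(p_j)\to0$ by Lemma \ref{lem:F} i., and $y+P\subset\ol\Omega$ by \eqref{eq:geo}. So $\Omega$ is a half-space or a slab, and $P$ is parallel to $\partial\Omega$. If $\xi$ is the unit normal of $P$, we conclude that $|\partial_\xi u|\ge|Du|/2\geq1$ near $y$. Thus $u$ is monotone on the short normal segments near $y$. Their lifts have infinite length by completeness, so $u$ tends to $+\infty$ on all of them or to $-\infty$ on all of them. By monotonicity the convergence is locally uniform.
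\end{proof}

From now until the end of section \ref{sec:convex}, $\Sigma$ is a translator which is a proper graph over a convex domain $\Omega$, and $0\in\Sigma$. On each component of $\partial\Omega$ the limit of $u$ is either $+\infty$ or $-\infty$. We extend $u$ by this value to the adjacent component of $\R^n\setminus\Omega$, and put
\[
K=\{x_{n+1}\ge u\},\qquad K_t=K+te .
\]
The sets $K_t$ are closed, decrease in $t$, and have boundary $\Sigma_t$. The normal $\nu$ points into $K$. We write $|\cdot|$ for $n$-dimensional area.

\begin{lemma}\label{lem:OM}
For every bounded open set $V$ with Lipschitz boundary,
\[
|\Sigma\cap V|\le|\partial V\setminus\operatorname{int}K| .
\]
In particular $|\Sigma\cap B_r(x)|\le C(n)r^n$ for all $x$ and $r$.
\end{lemma}

\begin{proof}
The set $\{u<+\infty\}$ is $\Omega$, a half-space or $\R^n$, so it is open and convex. Choose a convex open set $\Omega'$ compactly contained in it and containing the projection of $K\cap\ol V$. Replacing $V$ by $V\cap(\Omega'\times\R)$ does not increase its perimeter and does not change it near $K$. So we may assume that $V\setminus K$ is compactly contained in $\Omega\times\R$. There $\nu$ extends to a vertically invariant unit vector field with divergence $-H<0$. The divergence theorem on $V\setminus K$ gives the inequality.
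\end{proof}

The next two lemmas also hold for rescalings of the flow. We call a continuous function a \emph{subsolution} at a point if it is touched from below there by a smooth function $\tilde v$ with $(\partial_t-\Delta)\tilde v\le0$ at that point.

\begin{lemma}\label{lem:loc}
Let $y\in\Sigma_{t_1}$ and $Q>0$. Let $v$ be a continuous function on the part of the flow in $\ol{B_\rho(y)}\times[t_0,t_1]$ which is a subsolution wherever it is positive. If $v\le Q$ everywhere and $v\le0$ at time $t_0$, then for every integer $m\ge1$
\[
v(y,t_1)\le Q\left(\frac{(2n+4m)(t_1-t_0)}{\rho^2}\right)^m .
\]
\end{lemma}

\begin{proof}
The function $\phi=|x-y|^2+(2n+4m)(t-t_0)$ satisfies $(\partial_t-\Delta)\phi=4m$ and $|\nabla\phi|^2\le4\phi$. Hence $(\partial_t-\Delta)\phi^m\ge4m\phi^{m-1}>0$ for $t>t_0$, and the maximum principle gives $v\le Q\rho^{-2m}\phi^m$.
\end{proof}

The following is a quantitative form of the expanding hole theorem of \cite{W00}.

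\begin{lemma}\label{lem:hole}
Let $0<w\le r/(10n)$. Suppose that $K_t\cap B_{4r}(y)$ lies within distance $w$ of a hyperplane through $y$, and that $K_t\cap B_r(y)=\emptyset$. Then $K_{t+16rw}\cap B_{2r}(y)=\emptyset$.
\end{lemma}

\begin{proof}
After a rigid motion and a time translation, $y=0$, $t=0$ and the hyperplane is $\{x_1=0\}$. Write $x=(x_1,x')$, put $a=r/(2w)\ge5n$, and consider
\[
f=|x'|^2-ax_1^2-\tfrac14r^2-\tfrac12at
\]
on $\Sigma_t\cap\ol{B_{3r}}$ for $0\le t\le16rw$. Since $|x_1|\le w$, this function is positive at $t=0$ and on $\partial B_{3r}$. At a first zero of $f$, the normal is parallel to $(-ax_1,x')$ and $|x'|\ge r/2\ge a|x_1|$. So $1-\nu_1^2\ge1/2$ there, and
\[
(\partial_t-\Delta)f\ge-\tfrac12a-2n+2a(1-\nu_1^2)\ge\tfrac12a-2n>0,
\]
which is impossible. Thus $f>0$, and $\Sigma_{16rw}$ misses $B_{2r}$. Since $0\notin K_{16rw}$, so does $K_{16rw}$.
\end{proof}

\section{Limit flows}\label{sec:limits}

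Consider a sequence of flows $K^i_t$ obtained from $K_t$ by rigid motions, time translations and parabolic dilations. By Lemma \ref{lem:OM} and Brakke compactness \cite{Ilm}, along a subsequence the area measures of $\Sigma^i_t=\partial K^i_t$ converge for every $t$ to an integral Brakke flow $\mu_t$. By the monotonicity formula, the spacetime tracks converge in the local Hausdorff sense to its support $\cM\subset\R^{n+1}\times\R$. After passing to a further subsequence, the complement of $\cM$ is the disjoint union of two open sets $I$ and $O$, whose compact subsets eventually lie inside and outside the sets $K^i_t$, respectively. Put $\cK=\cM\cup I$.

We call this data a \emph{limit flow}, and denote time slices by a subscript. Limits of limit flows are limit flows, by a diagonal argument. The sets $\cK_t$ and $I_t$ decrease in $t$, and Lemma \ref{lem:OM} gives
\begin{equation}\label{eq:OM}
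\mu_t(V)\le|\partial V\setminus I_t| .
\end{equation}
A limit flow is \emph{static} if it does not depend on $t$. Its support is then $S\times\R$, where $S$ is the support of a stationary integral varifold. A hyperplane of multiplicity two will be called a \emph{double plane}. We use the following results.

\begin{enumerate}[(a)]
\item (Monotonicity \cite{H90,W97}.) The Gaussian density $\Theta$ is at least one on $\cM$. It is at most the entropy, which equals the density at infinity and does not increase in limits. Tangent flows and blow-downs are \emph{self-similar}: $\cM_t=\sqrt{-t}\,S$ for $t<0$, where $S$ is the support of an integral varifold which is stationary for the weight $e^{-|x|^2/4}$. If $\Theta(X)$ equals the entropy, the flow agrees before $X$ with its tangent flow at $X$.

\item (Local regularity \cite{W05}.) If $\Theta(X)=1$, the convergence is smooth with multiplicity one in a full spacetime neighborhood of $X$. In particular $I$ lies on one side of $\cM$ near $X$, and $O$ on the other.

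\item (Schoen and Simon \cite{ScS}.) Let $S$ be a stable embedded minimal hypersurface with $\cH^{n-2}(\operatorname{sing}S)=0$ and area ratios bounded by $C(n)$. Then $\operatorname{sing}S$ has dimension at most $n-7$, and is empty if $n\le6$. There is $\eps_0=\eps_0(n)>0$ such that, if $S\cap B_r$ lies within distance $\eps_0r$ of a hyperplane, then $S$ is smooth with $|A|\le C/r$ in $B_{r/4}$. In a Riemannian manifold, a sequence of smooth stable embedded minimal hypersurfaces with locally bounded area has a subsequence which converges as varifolds, and smoothly outside a closed set of dimension at most $n-7$.

\item (Zhu \cite{Zhu}; the smooth case is in \cite{CM}.) Let $S$ be the connected support of an integral varifold which is stationary for the Gaussian weight and has finite entropy. Suppose that $\cH^{n-1}(\operatorname{sing}S)=0$, and that the regular part is orientable with $H\ge0$. Then $S$ is a stationary cone or a round cylinder $S^k(\sqrt{2k})\times\R^{n-k}$.
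\end{enumerate}

We fix $\eps_0\le1/(40n)$ as in (c). For a static or self-similar limit flow, call $x\in S$ \emph{flat} if some tangent cone at $x$ is supported in a hyperplane. Tangent cones at $x$ are tangent flows at $(x,-1)$, so they are static limit flows. If a self-similar limit flow is a cone, its backward time translates converge to a static limit flow with the same $S$.

\begin{lemma}\label{lem:static}
\begin{enumerate}[i.]
\item At a regular point of a static limit flow, the multiplicity equals the number of sides of $S$ lying in $O$. In particular it is $1$ or $2$.
\item The regular part of a static limit flow is stable.
\item For a static or self-similar limit flow, the points of $S$ which are not flat form a set of dimension at most $n-3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta$ be the multiplicity. Applying \eqref{eq:OM} to thin neighborhoods of a disc in $S$ shows that $\theta$ is at most the number of sides in $O$. If $\theta=1$, exactly one side is in $O$, by (b). This proves i.

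Let $\phi\ge0$ be smooth and supported in a compact domain $D$ in a component of the regular part. Apply \eqref{eq:OM} to the set of points over $D$ at normal distance less than $\eta+\tau\phi$, and let $\eta\to0$. By i.\ and the second variation formula,
\[
\theta|D|\le\theta\Big(|D|+\frac{\tau^2}2\int\big(|\nabla\phi|^2-|A|^2\phi^2\big)\Big)+O(\tau^3).
\]
This proves ii.

For iii.\ we first show that a static limit flow cannot be a union of three or more half-hyperplanes with a common boundary. By stationarity, each complementary sector would have angle less than $\pi$. By i., one sector lies in $O$. Let $\theta_1,\theta_2$ be the multiplicities of its faces. In the cross-section of the sector, let $T$ be the triangle with two unit sides on these faces. Its third side has length $c<2$. Apply \eqref{eq:OM} to the $\eta$-neighborhood of $T\times[0,\ell]^{n-1}$, divide by $\ell^{n-1}$, and let $\ell\to\infty$ and $\eta\to0$. By i.\ we get
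\[
\theta_1+\theta_2\le c+(\theta_1-1)+(\theta_2-1),
\]
a contradiction.

Now a tangent cone which is invariant under an $(n-2)$-dimensional subspace is the product of that subspace with the cone over a geodesic network in $S^2$ \cite{AA}. By what we have just shown, the network has no vertices, so it is a great circle. Thus iii.\ follows from the stratification theorem (see \cite{W97}).
\end{proof}

We record a consequence of (a), (b) and Lemma \ref{lem:static}. Suppose a static or self-similar limit flow has entropy at most $2$. If some flat point has density two, the flow is a double plane. Otherwise all flat points have density one. Hence
\begin{equation}\label{eq:alt}
\begin{gathered}
\text{either $S$ is a double plane,}\\
\text{or $\dim\operatorname{sing}S\le n-3$ and the regular part has multiplicity one.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:plane}
Suppose that a limit flow has entropy at most $2$, that $\cM\neq\emptyset$, and that some hyperplane $P$ lies in $\cK_t$ for all $t$. Then $\cK_t$ does not depend on $t$. Either $\cK_t=P$, or $\cK_t$ is a half-space or a slab of positive width whose boundary has multiplicity one.
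\end{lemma}

\begin{proof}
Let $P=\{x_1=0\}$. We first show that a self-similar limit flow with entropy at most $2$ and $P\subset\cK_{-1}$ has $S=P$. This is clear if it is a double plane. Otherwise, by \eqref{eq:alt}, each regular point has exactly one side in $O$, and this side lies in $\{x_1>0\}$ or in $\{x_1<0\}$. Accordingly the regular part is the union of two relatively open and closed sets $S^\pm\subset\{\pm x_1\ge0\}$. Since $\cH^{n-1}(\operatorname{sing}S)=0$, the usual cutoff argument shows that each of them is stationary for the Gaussian weight. Testing with the constant field $e_1$ gives
\begin{equation}\label{eq:half}
\int_{S^\pm}x_1e^{-|x|^2/4}=0 .
\end{equation}
So $S^\pm\subset P$, and $S=P$.

Now consider the given flow. By the first step, its blow-downs and its tangent flows at points $X\in\cM\cap(P\times\R)$ are all supported in $P$. If one such $X$ has density two, then $\cK_t=P$ before $X$ by (a), and hence for all $t$ because $\cK_t$ decreases.

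Otherwise (b) applies at each such $X$. Near $X$ we may then write $\cK_t=\{x_1\le w(x',t)\}$, after a reflection, where $w\ge0$ solves the graphical mean curvature flow and vanishes at $X$. So $w=0$ at nearby earlier times by the strong maximum principle, and at nearby later times because $\partial_tw\le0$. Hence $\cM$ is the disjoint union of three closed sets: one in $\{x_1>0\}$, one in $\{x_1<0\}$, and one which is empty or equal to $P\times\R$. Each nonempty part carries a Brakke flow whose density at infinity is at least one. By (a) and (b), equality holds only for a static hyperplane.

If the blow-down has multiplicity one, the proof is complete. If it has multiplicity two, then $O$ meets both sides of $P$ by Lemma \ref{lem:static} i. On the other hand, either $P\times\R\subset I$, or $P\times\R\subset\cM$ with $I$ adjacent to it on one side. In both cases at least two of the three parts are nonempty. Their densities at infinity add up to $2$, so they are two static parallel hyperplanes of multiplicity one.
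\end{proof}

\begin{lemma}\label{lem:alive}
Suppose that a limit flow has entropy at most $2$ and that $\cK_\infty=\bigcap_t\cK_t$ is nonempty. Suppose also that, for all large $r$, the set $\cK_\infty\cap B_r$ lies within distance $\eps_0r$ of a hyperplane. Then $\cK_t$ does not depend on $t$, and is either a hyperplane or a slab of positive width whose boundary has multiplicity one.
\end{lemma}

\begin{proof}
Take a limit of forward time translates. Since $\cK_t$ and $I_t$ decrease, the new limit flow has $\cK=\cK_\infty\times\R$ and support $S\times\R$. Here $S\neq\emptyset$ has zero Lebesgue measure. For the approximating smooth flows, the integral of $H$ over a bounded spacetime region is the volume swept out, and this tends to zero. By Allard's compactness theorem $\mu_t$ is therefore stationary for almost every $t$, and by Brakke's inequality it is nonincreasing in $t$. Letting $t\to\infty$ once more, we obtain a static limit flow with the same $S$.

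By \eqref{eq:alt}, Lemma \ref{lem:static} ii.\ and (c) with $r\to\infty$, the set $S$ is a union of hyperplanes. So $\cK_\infty$ contains a hyperplane and Lemma \ref{lem:plane} applies. A half-space is excluded by the hypothesis on $\cK_\infty$.
\end{proof}

We can now prove the analogue of White's sheeting theorem \cite{W00}.

\begin{proposition}\label{prop:sheet}
Suppose that a limit flow satisfies $\emptyset\ne\cK_t\subset P$ for $t_1<t<t_2$, where $P$ is a hyperplane. Then on compact subsets of $\R^{n+1}\times(t_1,t_2)$, for large $i$, the set $K^i_t$ is the region between two graphs over $P$, and both graphs converge smoothly to $P$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:hole}, a hole in $\cK_t$ would reach any size in an arbitrarily short time. So $\cK_t=P$ for $t_1<t<t_2$. By \eqref{eq:OM}, $\mu_t\le2\cH^n\lfloor P$ for these times.

It suffices to bound $|A|$ locally. Indeed, $\Sigma^i_t$ then consists of graphs converging smoothly to $P$. Their number is positive and at most two, and it is even because both sides of $P$ lie in $O$.

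Suppose that there is no such bound. By point selection there are points $(y_i,\tau_i)$ in a compact subset of $\R^{n+1}\times(t_1,t_2)$ with $Q_i=|A|(y_i,\tau_i)\to\infty$, such that $|A|\le2Q_i$ on the backward parabolic ball of radius $1/Q_i$ about $(y_i,\tau_i)$. Fix $r_0>0$ such that the times $\tau_i\pm3r_0^2$ stay in a compact subset of $(t_1,t_2)$.

Call $r$ \emph{thin} for the $i$-th flow if $K^i_{\tau_i-r^2}\cap B_r(y_i)$ lies within distance $\eps_0r$ of a hyperplane through $y_i$. Let $s_i$ be the infimum of the numbers $s\ge1/Q_i$ such that all $r\in[s,r_0]$ are thin. Then $s_i\to0$. For large $i$ we have
\begin{equation}\label{eq:alive}
\dist\big(y_i,K^i_{\tau_i+r_0^2}\big)\le s_i .
\end{equation}
Otherwise we could apply Lemma \ref{lem:hole} successively with $r=2^ks_i\le r_0/4$ and $w=4\eps_0r$. Each step takes time at most $r^2$, so $K^i_{\tau_i+2r_0^2}$ would miss $B_{r_0/4}(y_i)$. This contradicts $\cK_t=P$.

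Rescale by $1/s_i$ about $(y_i,\tau_i)$ and pass to a limit flow $\cK'$. Its entropy is at most $2$, by monotonicity from a fixed earlier time in $(t_1,t_2)$ and the bound on $\mu_t$. By \eqref{eq:alive} and the thinness of all scales between $s_i$ and $r_0$, Lemma \ref{lem:alive} applies to $\cK'$.

If $\cK'$ is a slab of positive width, the convergence is smooth by (b). Then $s_iQ_i\to0$, contrary to $s_i\ge1/Q_i$. If $\cK'$ is a hyperplane, all $r\in[s_i/2,s_i]$ are thin for large $i$, so $s_i=1/Q_i$. The rescaled flows then have $|A|\le2$ in a backward parabolic neighborhood of the origin, and they converge to a hyperplane in the Hausdorff sense. By the derivative estimates, $|A|(0,0)\to0$. But $|A|(0,0)=1$.
\end{proof}

We turn to the blow-downs of $\Sigma_t$ itself, that is, the limits of $r_i^{-1}K_{r_i^2t}$ with $r_i\to\infty$. They are invariant under translation in the direction $e$, since translating the rescaled flow by $ae$ amounts to shifting time by $a/r_i$. Let $\beta(r)$ be the least number such that $K_{-r^2}\cap B_r$ lies within distance $\beta(r)r$ of a hyperplane through the origin.

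\begin{proposition}\label{prop:blow}
Exactly one of the following holds.
\begin{enumerate}[i.]
\item All blow-downs of $\Sigma_t$ are round cylinders of multiplicity one.
\item All blow-downs are double planes, and $\beta(r)\to0$ as $r\to\infty$.
\item All blow-downs are nonflat minimal cones. In this case $n\ge8$, $\Omega=\R^n$ and $|A|/H$ is unbounded.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $S$ be the time $-1$ slice of a blow-down, and let $x\in S$ be flat. If the density at $x$ is one, then (b) applies, and $S$ is smooth near $x$ with $H\ge0$ for the normal pointing into $I$. If the density is two, then Proposition \ref{prop:sheet} and a diagonal argument show that, in a fixed neighborhood of $(x,-1)$, the rescaled flows consist of two graphs with uniformly bounded derivatives. The two limiting graphs are ordered and both pass through $(x,-1)$. By the strong maximum principle they coincide for $t\le-1$ near this point. So $S$ is smooth near $x$, and $H=0$ there because the two sheets are mean convex for opposite normals.

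By Lemma \ref{lem:static} iii., $\dim\operatorname{sing}S\le n-3$. In particular the complement of the singular set is simply connected, so the regular part is two-sided. By (d), each component of $S$ is a cone or a cylinder. A cylinder meets every other cylinder and every $n$-dimensional cone, and all cones meet at the origin. So $S$ is a single cone or a single cylinder. In the latter case $H>0$, and the multiplicity is one.

The continuous function $r\mapsto\dist(0,\Sigma_{-r^2})/r$ tends to $\sqrt{2k}$ along a sequence giving a cylinder, and to $0$ along a sequence giving a cone. It therefore has a limit as $r\to\infty$. So either i.\ holds or all blow-downs are cones. Assume the latter. No blow-down is a hyperplane of multiplicity one, since $\Sigma$ would then be a hyperplane with $H=0$.

Suppose that one blow-down is a double plane, so that the entropy is $2$ and $\liminf\beta=0$. If $r_i\to\infty$ and $\beta(r_i)\le\eps_0$, then Lemma \ref{lem:alive}, applied to the associated static cone, shows that every blow-down along $r_i$ is a double plane. Hence $\beta\to0$ uniformly on $[r_i,2r_i]$. It follows that for large $r$ the inequality $\beta(r)\le\eps_0$ propagates to $[r,2r]$, and so to all larger radii. This gives ii.

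In the remaining case every blow-down is a nonflat cone. Its singular set contains the line $\R e$, so $n\ge8$ by Lemma \ref{lem:static} ii.\ and (c). A stationary cone contained in a half-space is flat, as in \eqref{eq:half}, so $\Omega=\R^n$. Finally, the convergence is smooth on the regular part, where $H=0$. A bound $|A|\le CH$ would make the regular part totally geodesic. Since $\dim\operatorname{sing}S\le n-3$, the cone would be a hyperplane.
\end{proof}

\section{Convexity}\label{sec:convex}

We show that $\Sigma$ is convex in cases i.\ and ii.\ of Proposition \ref{prop:blow}. Put $\kappa^-=\max(-\kappa_1,0)$. At any point $p$, the function $\kappa^-$ is touched from below by a smooth function $h$ with
\begin{equation}\label{eq:supp}
Lh=-|A|^2h,\qquad|\nabla h|\le|\nabla A|\qquad\text{at }p .
\end{equation}
Indeed, take $h=0$ if $\kappa_1(p)\ge0$. Otherwise take $h=-A(\xi,\xi)$, where $\xi$ is a unit eigenvector for $\kappa_1(p)$, extended by parallel transport along the geodesics from $p$.

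\subsection{Cylindrical blow-down}

\begin{proposition}\label{prop:cyl}
If all blow-downs are cylinders, then $\Sigma$ is convex.
\end{proposition}

\begin{proof}
Fix $0<\eps<1$ and put $G=\kappa^-+\eps|A|$ and $f=G/H$.

\begin{claim}\label{cl:sub}
There is $q=q(n,\eps)$ such that $f^q$ is a subsolution on $\{f>2\eps\}$.
\end{claim}

\begin{proof}
Since $\nabla A$ is totally symmetric, the equality $|\nabla A|=|\nabla|A||\neq0$ forces $A$ to have rank one. The compact set of symmetric matrices with $|A|=1$, $H\ge0$ and $G\ge2\eps H$ contains no matrix of rank one. So there is $c=c(n,\eps)\in(0,1)$ with $|\nabla A|^2-|\nabla|A||^2\ge c|\nabla A|^2$ on $\{f>2\eps\}$.

At a point of this set, replace $\kappa^-$ by the function $h$ in \eqref{eq:supp}. By \eqref{eq:L}, and since $G\geq\eps|A|$ and $|\nabla G|\le2|\nabla A|$,
\[
LG\ge-|A|^2G+\eps c\frac{|\nabla A|^2}{|A|}\ge-|A|^2G+c'\frac{|\nabla G|^2}G,\qquad c'=\frac{\eps^2c}4 .
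\]
With $a=\nabla\log G$ and $d=\nabla\log f$, this gives
\[
L\log f\ge|a-d|^2-(1-c')|a|^2\ge-|d|^2/c' .
\]
So $Lf^q\ge0$ for $q=1/c'$.
\end{proof}

Let $\mathcal P_R$ be the part of the flow in $\ol{B_R}\times[-R^2,0]$. Given $\Lambda\geq2$, for all large $R$ the hypersurface $R^{-1}\Sigma_{-2R^2}$ is smoothly close in $\ol{B_\Lambda}$ to a cylinder of radius $2\sqrt k$, by (b). Hence
\begin{equation}\label{eq:init}
H\ge\frac1{3R}\quad\text{and}\quad f<2\eps\qquad\text{on }\Sigma_{-2R^2}\cap\ol{B_{\Lambda R}} .
\end{equation}
Apply Lemma \ref{lem:loc} to $v=1/(3R)-H$, with $m=1$, $\rho=(\Lambda-1)R$ and $\Lambda$ large. We obtain $H\ge1/(6R)$ on $\mathcal P_R$ for all large $R$.

The interior estimate of Ecker and Huisken \cite[Theorem 3.1]{EH} bounds $|A|$ at a point of a graphical flow by $C(n)\sup\langle\nu,e\rangle^{-2}$, where the supremum is over a backward parabolic ball of fixed radius. So $|A|\le CR^2$ and $f\le CR^3$ on $\mathcal P_R$. Thus
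\[
Q(R):=\sup_{\mathcal P_R}\big(f^q-(2\eps)^q\big)_+\le CR^{3q}.
\]
By Claim \ref{cl:sub}, \eqref{eq:init} and Lemma \ref{lem:loc}, we have $Q(R)\le C(m,n)\Lambda^{-2m}Q(\Lambda R)$ for all large $R$. Choose $2m>3q+1$, and then $\Lambda$ so large that $C(m,n)\Lambda^{-2m}\le\Lambda^{-3q-1}$. Iterating,
\[
Q(R)\le C\Lambda^{-j(3q+1)}(\Lambda^jR)^{3q}\to0\qquad\text{as }j\to\infty .
\]
So $f\le2\eps$ on $\Sigma$. Since $\eps$ is arbitrary, $\kappa^-=0$.
\end{proof}

\subsection{Planar blow-down}

For horizontal $e_1$ we write $g=|e_1^T|=\sqrt{1-\nu_1^2}$. Note that $H\le g$. By \eqref{eq:L},
\begin{equation}\label{eq:g2}
Lx_1^2=2g^2,\qquad Lg^2=2|A|^2(1-g^2)-2|Ae_1^T|^2\ge2|A|^2(1-2g^2).
\end{equation}

\begin{proposition}\label{prop:slab}
If all blow-downs are double planes, then $K$ lies in a vertical slab.
\end{proposition}

\begin{proof}
Let $P_r$ be a hyperplane realizing $\beta(r)$. For large $r$, the set $K_{-r^2}\cap B_r$ comes within distance $o(r)$ of every point of $P_r\cap B_r$. Hence
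\begin{equation}\label{eq:angle}
\angle(P_r,P_{r'})\le C\big(\beta(r)+\beta(r')\big)\qquad\text{for }r\le r'\le2r .
\end{equation}

\begin{claim}\label{cl:decay}
After a rotation fixing $e$, we have $|x_1|\le Cr^{1/4}$ on $K_{-r^2}\cap B_r$ for all large $r$.
\end{claim}

\begin{proof}
Put $b(r)=\sup_{r'\ge r}\beta(r')>0$. We show that $b(2r)\le2^{-3/4}b(r)$ for large $r$. If not, there are $r_i\to\infty$ with
\[
\beta(2r_i)>2^{-3/4}\eps_i,\qquad\eps_i:=b(r_i)\to0 .
\]
Rescale by $1/r_i$ and rotate so that $P_{r_i}=\{x_1=0\}$. By \eqref{eq:angle}, the rescaled flows satisfy $|x_1|\le C\eps_iR(1+\log R)$ on $K^i_{-R^2}\cap B_R$ for $R\ge1$. By Proposition \ref{prop:sheet}, on compact subsets of $\{t<0\}$ the set $K^i_t$ is the region between two graphs $v_i^-<v_i^+$ which tend smoothly to zero.

Along a subsequence, $v_i^\pm/\eps_i$ converge to solutions $v^\pm$ of the heat equation on $\R^n\times(-\infty,0)$. These grow at most like $R\log R$ on parabolic balls of radius $R$. By interior estimates they are affine and independent of $t$. Since $v^-\le v^+$, we have $v^\pm=l+c^\pm$ with the same linear function $l$. Also $|c^\pm|=|v^\pm(0,-1)|\le1$. So $K^i_{-4}\cap B_2$ lies within distance $(1+o(1))\eps_i$ of the hyperplane $\{x_1=\eps_il\}$. This gives $\beta(2r_i)\le(\frac12+o(1))\eps_i$, a contradiction.

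Thus $\beta(r)\le Cr^{-3/4}$. By \eqref{eq:angle}, $P_r$ converges at the same rate to a hyperplane. This hyperplane is the blow-down, so it contains $e$.
\end{proof}

\begin{claim}\label{cl:wide}
For large $T$ and $-2T\le t\le-T$, the set $K_t\cap B_{2T^{2/3}}$ is the region between two graphs $v^\pm$ over $\{x_1=0\}$. On these graphs $g\to0$ uniformly as $T\to\infty$.
\end{claim}

\begin{proof}
By Claim \ref{cl:decay}, $|x_1|\le w:=CT^{1/6}$ on $K_t\cap B_{30T^{2/3}}$ for $t\ge-T^{4/3}$. Let $y\in\{x_1=0\}$ with $|y|\le2T^{2/3}$. Suppose that $K_{-T/2}$ misses $B_{T^{1/3}}(y)$. Apply Lemma \ref{lem:hole} successively with the radii $2^kT^{1/3}\le3T^{2/3}$. The hole reaches the origin after a time $O(wT^{2/3})=O(T^{5/6})<T/2$. This is impossible because $0\in K_0$.

So $\dist(y,K_{-T/2})\le T^{1/3}$. Consequently every limit of the flows rescaled by $T^{-1/2}$ about such points $(y,0)$, with $T\to\infty$, satisfies $\emptyset\neq\cK_t\subset\{x_1=0\}$ for $t<-1/2$. The claim follows from Proposition \ref{prop:sheet}.
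\end{proof}

Let $D(T)$ be the supremum of $g^2$ on $\Sigma_{-T}\cap B_{T^{2/3}}$. By Claim \ref{cl:wide}, $D(T)\to0$. By \eqref{eq:g2}, $g^2$ is a subsolution in the region described in that claim. Apply Lemma \ref{lem:loc} to $g^2-D(2T)$ on the time interval $[-2T,-T]$, with $\rho=T^{2/3}/2$ and $m=12$. Since $2^{2/3}>3/2$, we get
\[
D(T)\le D(2T)+CT^{-4},\qquad\text{and hence}\qquad D(T)\le CT^{-4}.
\]
Because $H\le g$, it follows that $|\partial_tv^\pm|+|Dv^\pm|\le C|t|^{-2}$ for $|x'|\le|t|^{1/2}$ and $t$ very negative. Integrating in $t$ along $x'=0$, and then in $x'$, we see that $v^\pm$ are bounded in this region. Every point of $K$ lies in $K_t\cap B_{|t|^{1/2}}$ for $t$ very negative, so $x_1$ is bounded on $K$.
\end{proof}

\begin{proposition}\label{prop:slabconvex}
If all blow-downs are double planes, then $\Sigma$ is convex.
\end{proposition}

\begin{proof}
The entropy is $2$, and by Proposition \ref{prop:slab} we may assume that $K\subset\{|x_1|\le W\}$.

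\begin{claim}\label{cl:flat}
If $H(p_j)\to0$, then $|A|(p_j)\to0$ and $g(p_j)\to0$.
\end{claim}

\begin{proof}
The translators $\Sigma-p_j$ are minimal for the metric $e^{2x_{n+1}/n}\delta_{ij}$, and they are stable because $H$ is a positive Jacobi field. By (c), a subsequence converges to a limit $\Sigma'$, smoothly outside a closed set $Z$ of dimension at most $n-7$. We may assume that the flows $\Sigma^j_t=\Sigma_t-p_j$ converge to a limit flow.

Suppose that $\langle\nu,e\rangle\ne0$ everywhere on $\Sigma'\setminus Z$. Let $\Phi=(4\pi)^{-n/2}e^{-|x|^2/4}$. Then for some $\delta>0$ and all large $j$, the integral of $\Phi$ over $\Sigma^j_{-1}\cap\{H<\delta\}$ is less than $1/2$. The monotonicity formula for the subsolution $(\delta-H)_+$ gives
\[
\delta-H(p_j)\le\int_{\Sigma^j_{-1}}(\delta-H)_+\Phi\le\frac\delta2 ,
\]
a contradiction.

So $\langle\nu,e\rangle$ vanishes at a point of $\Sigma'\setminus Z$. By the strong maximum principle it vanishes on the whole component through that point. A vertical line meeting this component stays in it unless it meets $Z$. The projection of the component to $\R^n$ has dimension $n-1$, so some such line misses $Z$. Hence $\cK_\infty\neq\emptyset$. By Lemma \ref{lem:alive}, the limit flow is a static hyperplane or slab, necessarily parallel to $\{x_1=0\}$. The convergence is smooth by Proposition \ref{prop:sheet} or by (b), and the claim follows.
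\end{proof}

In particular \eqref{eq:F} holds, and $|A|$ is bounded by Lemma \ref{lem:F}. Put $\psi=\sqrt{1+|x|^2}$. This function is proper on $\Sigma$, with $|\nabla\psi|\le1$ and $|L\psi|\le C$.

\begin{claim}\label{cl:tilt}
There is a constant $C$ such that $g\le CH$ and $|A|\le CH$.
\end{claim}

\begin{proof}
Where $g>0$, let $\tau=e_1^T/g$. From \eqref{eq:g2} we obtain the identity
\[
g\,(Lg+|A|^2g)=|A|^2-|A\tau|^2 ,
\]
which for minimal hypersurfaces underlies the tilt estimate in \cite{ScS}. If $|A|\ge2H$, then $A/|A|$ stays away from the matrices of rank one, so $|A|^2-|A\tau|^2\ge c(n)|A|^2$.

Put $k=1/(4W^2)$. By Claim \ref{cl:flat} we can choose $\Lambda$ such that $4/\Lambda^2<k$ and $g^2\le c(n)$ on $\{H<1/\Lambda\}$. Let $w=g-\Lambda H$. On $\{w>0\}$ we have $H<g/\Lambda\le 1/\Lambda$ and
\[
Lw=-|A|^2w+\frac{|A|^2-|A\tau|^2}g\ge-4H^2w\ge-\frac{4g^2}{\Lambda^2}w .
\]
Here the first inequality is immediate if $|A|\le2H$, and otherwise $Lw\ge|A|^2(c(n)-g^2)/g\ge0$.

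Suppose that $w>0$ somewhere. For $\sigma>0$, the function $\log w+kx_1^2-\sigma\psi$ attains its maximum on $\{w>0\}$. At the maximum point, $g\ge w\ge c_0>0$ with $c_0$ independent of small $\sigma$. Also $|\nabla\log w|\le2kWg+\sigma$ there. By \eqref{eq:g2},
\[
0\ge-\frac{4g^2}{\Lambda^2}-(2kWg+\sigma)^2+2kg^2-C\sigma\ge\Big(k-\frac4{\Lambda^2}\Big)c_0^2-C'\sigma .
\]
This is false for small $\sigma$. Hence $g\le\Lambda H$.

Thus $|\nu_j|\le\Lambda H$ for $j\ge2$. These functions solve the same equation as $H$, and $|A|$ is bounded. So the interior gradient estimate and the Harnack inequality give $|\nabla\nu_j|\le CH$ for $j\geq 2$. Where $g\le1/2$, differentiating $|\nu|^2=1$ gives $|\nabla\nu_1|\le CH$ as well, and so $|A|\le CH$. Where $g>1/2$, the function $H$ is bounded below and the same estimate holds.
\end{proof}

By Claim \ref{cl:tilt}, the functions
\[
f=\kappa^-/H\qquad\text{and}\qquad q=(\nu_2,\dots,\nu_n)/H
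\]
are bounded, and the operator $L_H=L+2\langle\nabla\log H,\nabla\,\cdot\,\rangle$ has bounded drift. By \eqref{eq:L} and \eqref{eq:supp}, $L_H|q|^2=2|\nabla q|^2$, and $L_Hf\ge0$ in the sense of lower support functions.

Suppose that $m=\sup f>0$. At a point where $f\ge m/2$, we have $\kappa_1\le-mH/2$ and $\kappa_n\ge H/n$. In the plane spanned by the two corresponding principal directions, choose a unit vector $\xi$ with $\langle A\xi,e_1\rangle=0$. Then $\eta=\nabla_\xi\nu=-A\xi$ satisfies $\eta_1=0$ and $|\eta|\ge cH$, where $c=\min(m/2,1/n)$. Write $\eta''=(\eta_2,\dots,\eta_n)$. Since $\langle\eta,\nu\rangle=0$, we have $\eta_{n+1}=-\eta''\cdot q$. Therefore
\[
H|\nabla_\xi q|=|\eta''+(\eta''\cdot q)q|\ge|\eta''|\ge\frac{|\eta|}{\sqrt{1+|q|^2}} .
\]
So $|\nabla q|\ge c_1>0$ on $\{f\ge m/2\}$.

Fix $\delta>0$ with $\delta\sup|q|^2<m/4$. For small $\sigma>0$, the function $f+\delta|q|^2-\sigma\psi$ attains its maximum at a point where $f\ge m/2$. There $0\ge2\delta c_1^2-C\sigma$, which is false for small $\sigma$. Hence $\kappa^-=0$.
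\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
Combine Propositions \ref{prop:blow}, \ref{prop:cyl} and \ref{prop:slabconvex}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:imm}]
If $\Sigma$ is $(n-1)$-convex, then $\kappa_n\le H$. Hence $\kappa_1\ge-(n-2)H$, and $|A|\le CH$. This inequality implies \eqref{eq:F}. Under \eqref{eq:F}, Proposition \ref{prop:graph} shows that $\Sigma$ is a proper graph over a convex domain. Case iii.\ of Proposition \ref{prop:blow} cannot occur if $|A|\le CH$ or if $n\le7$. In the other two cases $\Sigma$ is convex.
\end{proof}

We note that, once Proposition \ref{prop:graph} and Lemma \ref{lem:OM} have provided finite entropy, part i.\ can also be deduced from \cite[Theorem 1.3]{LNZ}.

\begin{proof}[Proof of Corollary \ref{cor:class}]
An entire graph does not lie in a vertical slab. By Propositions \ref{prop:blow} and \ref{prop:slab}, its blow-down is a cylinder of multiplicity one. By \cite[Theorem 1.2]{BL}, a flow with such a blow-down is, up to a Euclidean factor, a shrinking sphere, an ancient oval, a bowl soliton or one of the entire translators of \cite{HIMW}. The first two are not eternal.
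\end{proof}

\section{A nonconvex translator}\label{sec:example}

In this section we prove Theorem \ref{thm:ex}. On $\R^3$ write $r=\sqrt{x_1^2+x_2^2}$ and $y=x_3$, and put $z=x_4$. Let $\Omega=\{r>\cosh y\}$ and $\lambda\ge5$. We construct a complete graph over $\Omega$ with $H=\lambda\langle\nu,e\rangle$, that is, a solution of
\begin{equation}\label{eq:graph}
\Big(\delta_{ij}-\frac{u_iu_j}{1+|Du|^2}\Big)u_{ij}=\lambda .
\end{equation}
Dilating by $\lambda$ then gives the translator in the theorem.

For a hypersurface $r=\rho(y,z)$, with the normal pointing away from the axis and $N=1+|D\rho|^2$, we have $\sqrt N\langle\nu,e\rangle=-\rho_z$ and
\begin{equation}\label{eq:rot}
\sqrt N\,H=\frac{(1+\rho_z^2)\rho_{yy}-2\rho_y\rho_z\rho_{yz}+(1+\rho_y^2)\rho_{zz}}N-\frac1\rho .
\end{equation}

\begin{lemma}\label{lem:barrier}
\begin{enumerate}[i.]
\item For $b>1$, the domain $\{r>b\cosh y\}\subset\R^3$ is strictly mean convex.
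\item The function $\ol u=-\log(r/\cosh y-1)$ is a supersolution of \eqref{eq:graph} on $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $c=\cosh y$ and $s=\sinh y$. For $\rho=bc$, the right side of \eqref{eq:rot} equals
\[
\frac{b^2-1}{bc(1+b^2s^2)}>0 .
\]
This proves i.

The graph of $\ol u$ is given by $\rho=bc$, where now $b=1+q$ and $q=e^{-z}$. Then $\rho_z=-qc$ and $N=1+b^2s^2+q^2c^2\ge(1+q^2)c^2$. By \eqref{eq:rot},
\begin{align*}
\sqrt N\,H&=\frac{bc+bq^2c^3-2bq^2s^2c+(1+b^2s^2)qc}N-\frac1{bc}\\
&\le\Big(\frac bc-\frac1{bc}\Big)+\frac{bq}{1+q^2}\,qc+qc\\
&\le2qc+2qc+qc=5\sqrt N\,\langle\nu,e\rangle .
\end{align*}
Here $\nu$ is the upward normal because $\rho_z<0$. This proves ii.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
For large $j$, consider the bounded domain $\{(1+1/j)\cosh y<r<j\}$. Its faces are strictly mean convex and meet transversally along convex edges. Rounding these edges inside $\{r>j-1\}$, we obtain a smooth, rotationally symmetric, strictly mean convex domain $D_j$ compactly contained in $\Omega$.

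There is a solution $u_j\in C^\infty(\ol{D_j})$ of \eqref{eq:graph} with $u_j=\ol u$ on $\partial D_j$. This follows from the standard method \cite[Theorem 13.8]{GT}, with the following a priori estimates. Constants and bowl solitons bound the height. If $d$ is the distance to $\partial D_j$, then by strict mean convexity the boundary data plus or minus a large multiple of $d$ give barriers in a collar of $\partial D_j$. Finally, the derivatives of a solution satisfy a maximum principle. By the comparison principle, $u_j$ is rotationally symmetric, and by Lemma \ref{lem:barrier}
\begin{equation}\label{eq:upper}
u_j\le\ol u\qquad\text{in }D_j .
\end{equation}

The graphs of the $u_j$ have uniformly bounded curvature at intrinsic distance at least one from their boundaries. Otherwise a blow-up would give a complete nonflat two-sided minimal hypersurface in $\R^4$. It would be stable, since the normalized functions $\langle\nu,e\rangle$ converge to a positive Jacobi field. It would split off a line, since the orbits of the rotation have radius at least one. Its cross-section would then be a complete nonflat stable minimal surface in $\R^3$, contradicting \cite{FCS}.

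Let $p_j\to p\in\Omega$. At each point of the boundary of the graph of $u_j$, either $z=\log j$ or $r\geq j-1$. By \eqref{eq:upper}, $u_j(p_j)$ is bounded above. So the distance from $(p_j,u_j(p_j))$ to the boundary of the graph tends to infinity. Hence a subsequence of the graphs of $u_j-u_j(p_j)$, based at $(p_j,0)$, converges to a complete connected immersed hypersurface $\Sigma\subset\ol\Omega\times\R$. It is rotationally symmetric and satisfies $H=\lambda\langle\nu,e\rangle\ge0$.

\begin{claim}\label{cl:nonvert}
Every such limit has $\langle\nu,e\rangle>0$.
\end{claim}

\begin{proof}
Otherwise $\langle\nu,e\rangle\equiv0$ by the strong maximum principle. Then $\Sigma=M\times\R$, where $M\subset\ol\Omega$ is a complete minimal surface of revolution through $p$. Since $M$ misses the axis, it is a catenoid $r=\alpha\cosh((y-y_0)/\alpha)$. The inclusion $M\subset\ol\Omega$ gives $\alpha\le1$ on letting $|y|\to\infty$, and it gives $\alpha\ge\cosh y_0$ at $y=y_0$. So $M=\partial\Omega$. This is impossible because $p\in\Omega$.
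\end{proof}

By Claim \ref{cl:nonvert}, $|Du_j|$ is locally uniformly bounded in $\Omega$. Fix $p\in\Omega$. A subsequence of $u_j-u_j(p)$ converges smoothly on $\Omega$ to a solution $u$ of \eqref{eq:graph}. Let $\Sigma$ be the corresponding complete limit based at $(p,0)$. Its projection is open by Claim \ref{cl:nonvert}, so it lies in $\Omega$, and $\Sigma$ is contained in the graph of $u$. Since $\Sigma$ is complete and the graph is connected, the graph is equal to $\Sigma$. Thus it is complete.

If $\Sigma$ were convex, it would satisfy \eqref{eq:F} after dilation, and $\Omega$ would be convex by Proposition \ref{prop:graph}. But $\Omega$ contains circles around the axis and does not meet the axis. So $\Sigma$ is not convex.
\end{proof}

\end{document}
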